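\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\vol}{\mathrm{vol}}
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic maps and measure equivalence]{Harmonic maps and measure equivalence of negatively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a compact K\"ahler manifold of dimension at least two whose curvature is strongly negative in the sense of Siu. We prove that a finitely generated group which is $L^2$-measure equivalent to $\pi_1(N)$ is, modulo a finite normal subgroup, a lattice in the group of holomorphic and anti-holomorphic automorphisms of the universal cover. The proof constructs harmonic maps over a measure coupling and shows, by an averaged Bochner formula, that they are holomorphic or anti-holomorphic. For ball quotients we lower the exponent to one. This extends the rigidity theorem of Bader, Furman and Sauer from real hyperbolic lattices to all lattices in ${\rm PU}(n,1)$, $n\geq 2$.
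\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $N$ be a compact K\"ahler manifold of dimension at least two with strongly negative curvature. Siu proved that every compact K\"ahler manifold homotopy equivalent to $N$ is biholomorphic or anti-biholomorphic to $N$ \cite{Siu}. The theorem applies to quotients of the unit ball $\B^n$, where it recovers Mostow rigidity. It also applies to manifolds that are not locally symmetric. The first of these were found by Mostow and Siu \cite{MS}, and they exist in every dimension \cite{Zh}, \cite{ST}.

Measure equivalence, introduced by Gromov, is a much weaker relation between groups than isomorphism. For instance, any two lattices in the same Lie group are measure equivalent. Furman proved a converse in higher rank: a group measure equivalent to a lattice in a simple Lie group of higher rank is itself a lattice, up to finite groups \cite{Fu}. In rank one, the known results assume that the equivalence is integrable. Bader, Furman and Sauer proved rigidity under $L^1$-measure equivalence for real hyperbolic lattices \cite{BFS}. For ${\rm Sp}(n,1)$ and $F_{4(-20)}$ there is a superrigidity theorem for $L^2$ cocycles \cite{CZ}, \cite{FH}. The remaining family, ${\rm PU}(n,1)$, was left open in \cite{BFS}. A proof for it was proposed in the preprint \cite{Sav2}; as far as we know that argument was not completed, and we do not use it.

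The purpose of this paper is to settle the case of ${\rm PU}(n,1)$, as part of a measurable version of Siu's theorem. Write ${\rm Aut}^{\pm}(\tN)$ for the group of holomorphic and anti-holomorphic automorphisms of the universal cover $\tN$. Our main theorem is the following (see Theorem \ref{main}).

\begin{thm}\label{t1}
Let $N$ be a compact K\"ahler manifold of dimension $n\geq 2$ with strongly negative curvature, and let $H$ be a finitely generated group that is $L^2$-measure equivalent to $\pi_1(N)$. Then there is a homomorphism $H\to{\rm Aut}^{\pm}(\tN)$ with finite kernel whose image is a lattice. If $\tN$ is the ball, then $L^1$-measure equivalence suffices.
\end{thm}

This determines the equivalence classes completely (see Section \ref{s7}).

\begin{cor}\label{c1}
Let $H$ be a finitely generated group, and let $n\geq 2$.
\begin{enumerate}
\item $H$ is $L^1$-measure equivalent to a given lattice in ${\rm PU}(n,1)$, cocompact or not, if and only if its quotient by some finite normal subgroup is a lattice in ${\rm Aut}^{\pm}(\B^n)$.
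\item Let $N$ be as in Theorem \ref{t1}, and not a ball quotient. Then $H$ is $L^2$-measure equivalent to $\pi_1(N)$ if and only if its quotient by some finite normal subgroup is commensurable with $\pi_1(N)$.
\end{enumerate}
\end{cor}

We know of no earlier rigidity theorem of this kind for the groups in (2). We do not know whether the exponent $1$ suffices for them, and we prove nothing in the absence of integrability.

Our argument resembles the one by which Biswas and Kasuya \cite{BK} carried non-abelian Hodge theory over to Sasakian manifolds. Such a manifold is K\"ahler only transversally to a foliation. They equip a flat bundle with the harmonic metric of Corlette \cite{Cor}, and integrate Bochner formulas over the whole manifold. The extra direction drops out, and the Higgs equations follow. In our setting the two directions have the opposite roles. A coupling $\Omega$ of $\pi_1(M)$ with $\pi_1(N)$ defines the foliated space $(\Omega\times\tM)/(\pi_1(M)\times\pi_1(N))$. Its leaves are K\"ahler, the extra direction is a finite measure space, and it carries a flat bundle with fiber $\tN$. When $\tN$ is the ball, a section of this bundle is a Hermitian metric, up to scale, on a flat projective bundle. We construct a harmonic section and derive the Higgs equations by integrating over the whole space. The outcome is the following (see Theorem \ref{holo}).

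\begin{thm}\label{t2}
Let $M$ be a compact K\"ahler manifold of dimension at least two with negative sectional curvature, and let $N$ be a compact K\"ahler manifold with strongly negative curvature. Every $L^2$ coupling from $\pi_1(M)$ to $\pi_1(N)$ carries a unique equivariant family of nonconstant holomorphic or anti-holomorphic maps $\tM\to\tN$. Almost all of these maps are proper.
\end{thm}

Harmonic maps and Bochner formulas on measured foliations go back to Gromov \cite{Gr1} and to Corlette and Zimmer \cite{CZ}. The pointwise formula that we use is due to Siu and Sampson \cite{Siu}, \cite{Sam}. Siu needs a topological hypothesis to exclude maps of rank two. Here they are excluded by mass transport, which also yields properness. The passage from self-couplings to arbitrary groups is Furman's method \cite{Fu}, \cite{BFS}.

The improvement from $L^2$ to $L^1$ for the ball needs a second tool, the natural map of Besson, Courtois and Gallot \cite{BCG}. Natural maps were adapted to foliations in \cite{BC} and to cocycles in \cite{Sav1}, where rigidity is obtained when a volume invariant is maximal. What we add is a proof of maximality for every $L^1$ coupling. As in \cite{BFS}, it rests on a degree which integrability makes available.

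We also obtain a measurable form of a theorem of Sampson and Carlson--Toledo \cite{Sam}, \cite{CT}: for $M$ as in Theorem \ref{t2}, there is no $L^2$ coupling from $\pi_1(M)$ to the group of a closed real hyperbolic manifold (Corollary \ref{real}). In contrast, $\pi_1(M)$ embeds quasi-isometrically in a real hyperbolic space \cite{BS}.

\section{Couplings and invariant families}

\begin{definition}
Let $\Gamma$ and $\Lambda$ be finitely generated groups. A \emph{coupling from $\Gamma$ to $\Lambda$} is a nonzero standard $\sigma$-finite measure space $(\Omega,\mu)$ with a measure preserving action of $\Gamma\times\Lambda$, such that $\Lambda$ has a fundamental domain $X$ of finite measure and $\Gamma$ has a fundamental domain $Y$. Define $a:\Omega\to\Lambda$ and $b:\Omega\to\Gamma$ by
\[z\in a(z)X,\qquad z\in b(z)Y .\]
The coupling is $L^p$ if $X$ can be chosen so that $\int_X|a(\gamma z)|^p\,d\mu<\infty$ for every $\gamma\in\Gamma$, where $|\cdot|$ is a word length. It is an \emph{$L^p$-measure equivalence} if it is also an $L^p$ coupling from $\Lambda$ to $\Gamma$.
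\end{definition}

One-sided couplings are the measure subgroup couplings of \cite{DKLT}. An \emph{extension} of $\Omega$ is a coupling with an equivariant measure preserving map to $\Omega$. We use on it the preimages of $X$ and $Y$. All families below are measurable in $z\in\Omega$, and null sets are discarded without comment.

Until Section \ref{s7}, $M$ is a compact connected K\"ahler manifold of dimension $m\geq2$ with negative sectional curvature and K\"ahler form $\omega$. Also, $N$ is a closed connected Riemannian manifold of dimension at least two with negative sectional curvature, and $\Omega$ is a coupling from $\Gamma=\pi_1(M)$ to $\Lambda=\pi_1(N)$. Fix a finite symmetric generating set $S$ of $\Gamma$ and a point $o\in\tN$, and put $q(z)=a(z)o$. Fix smooth compactly supported functions $\chi_M,\chi_N\geq0$ on $\tM,\tN$ with
\[\sum_{\gamma}\chi_M\circ\gamma^{-1}=1,\qquad \sum_\lambda\chi_N\circ\lambda^{-1}=1 .\]

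A family of maps $f_z:\tM\to\tN$ is \emph{equivariant} if $f_{\gamma\lambda z}=\lambda\circ f_z\circ\gamma^{-1}$. A family of functions or tensors $u_z$ on $\tM$ is \emph{invariant} if $u_{\gamma\lambda z}=\gamma_*u_z$.

For a $\Lambda$-invariant function $u$ on $\Omega$, write $\E[u]=\int_Xu\,d\mu$. This does not depend on the fundamental domain, so $\E[u\circ\gamma]=\E[u]$. Hence the average $\E[u_z]$ of an invariant family of tensors is $\Gamma$-invariant, whenever it exists in $L^1_{loc}$. The translates of $d\chi_M$ sum to zero, and so do those of $\partial\overline\partial\chi_M$. It follows that
\begin{equation}\label{stokes}
\E\int_{\tM}d\chi_M\wedge u_z=0,\qquad \E\int_{\tM}\partial\overline\partial\chi_M\wedge u_z=0
\end{equation}
for invariant families of forms of the appropriate degree such that $\E\,|u_z|$ is locally integrable.

\begin{lemma}\label{sub}
Let $w_z$ be an invariant family of smooth subharmonic functions on $\tM$ with uniformly bounded gradient. Then almost every $w_z$ is harmonic.
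\end{lemma}

\begin{proof}
Integration by parts and \eqref{stokes} give $\E\int\chi_M\Delta w_z=0$. So $\Delta w_z=0$ on $\{\chi_M>0\}$, and by invariance on all of $\tM$.
\end{proof}

\begin{lemma}[Mass transport]\label{mt}
Let $u\geq0$ be a function on $\Omega\times\Gamma\times\Lambda$ that is invariant under the diagonal action of $\Gamma\times\Lambda$. Then
\begin{equation}\label{mt1}
\int_X\sum_\lambda u(z,e,\lambda)\,d\mu=\int_Y\sum_\gamma u(z,\gamma,e)\,d\mu .
\end{equation}
In particular, for an equivariant family of maps $f_z$ and an invariant family of functions $v_z\geq0$,
\begin{equation}\label{mt2}
\E\int_{\tM}\chi_M\,v_z=\int_Y\int_{\tM}(\chi_N\circ f_z)\,v_z\;d\mu .
\end{equation}
If the left side of \eqref{mt2} is finite, then for almost every $z\in\Omega$ the function $v_z$ is integrable over $f_z^{-1}(K)$ for all compact $K\subset\tN$.
\end{lemma}

\begin{proof}
Both sides of \eqref{mt1} equal $\int_\Omega u(z,e,e)\,d\mu$. To obtain \eqref{mt2}, take
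\[u(z,\gamma,\lambda)=\int_{\tM}(\chi_M\circ\gamma^{-1})\,(\chi_N\circ\lambda^{-1}\circ f_z)\,v_z .\]
If \eqref{mt2} is finite, then the $\Gamma$-invariant function $\int(\chi_N\circ f_z)v_z$ is finite almost everywhere on $Y$, hence on $\Omega$. Apply this at the points $\lambda z$, and note that finitely many translates of $\chi_N$ sum to $1$ on $K$.
\end{proof}

\section{Harmonic maps over a coupling}

\subsection{An a priori estimate}

The following inequality prevents a minimizing sequence from escaping to infinity.

\begin{prop}\label{poinc}
Assume that $\Omega$ is $L^1$. There is a constant $C$ with the following property. If $\Omega'$ is an extension of $\Omega$ and $p:\Omega'\to\tN$ is a $\Lambda$-equivariant map with $\E[d(p,q)]<\infty$, then
\[\E[d(p,q)]\leq C\Big(1+\sum_{\gamma\in S}\E\big[d(p(\gamma z),p(z))\big]\Big).\]
\end{prop}

\begin{proof}
For $y_0,y_1\in\tN$, let $\tau(y_0,y_1)\in\ell^1(\Lambda)$ be the function whose value at $\lambda$ is the integral of $\chi_N\circ\lambda^{-1}$ along the geodesic segment $[y_0,y_1]$. Its norm is $d(y_0,y_1)$. We claim that
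\begin{equation}\label{tau}
\|\tau(y_0,y_1)-\tau(y_0',y_1')\|_1\leq C_0+d(y_0,y_0')+d(y_1,y_1').
\end{equation}
By symmetry it suffices to treat the case $y_0=y_0'$. Let $c,c'$ be the unit speed segments from $y_0$ to $y_1,y_1'$, and put $2T=d(y_0,y_1)+d(y_0,y_1')-d(y_1,y_1')$. If the curvature is at most $-\kappa^2$, comparison gives $d(c(t),c'(t))\leq C_1e^{-\kappa(T-t)}$ for $t\leq T$. The map $y\mapsto(\chi_N(\lambda^{-1}y))_\lambda$ is Lipschitz into $\ell^1(\Lambda)$, so the interval $[0,T]$ makes a bounded contribution. The remaining parts of the two segments have total length $d(y_1,y_1')$. This proves \eqref{tau}.

Define $r_z:\Lambda\to\Gamma$ by $r_z(\lambda)=b(\lambda^{-1}z)$. Let $F_z\in\ell^1(\Gamma)$ be the push-forward of $\tau(q(z),p(z))$ by $r_z$. Then $F_{\lambda z}=F_z$, and $F=\E[F_z]$ has norm $\E[d(p,q)]$. Since $r_{\gamma z}=\gamma r_z$, the function $\gamma^{-1}F_{\gamma z}$ is the push-forward of $\tau(q(\gamma z),p(\gamma z))$ by the same map $r_z$. Its average is $\gamma^{-1}F$. Therefore
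\[\|\gamma^{-1}F-F\|_1\leq\E\big[C_0+d(q(\gamma z),q(z))+d(p(\gamma z),p(z))\big].\]
The middle term is integrable because $\Omega$ is $L^1$. Finally, $\Gamma$ is not amenable, so Reiter's criterion gives $\|F\|_1\leq C_2\sum_{\gamma\in S}\|\gamma^{-1}F-F\|_1$, with $C_2$ independent of $F$.
\end{proof}

\begin{cor}\label{nomeas}
Assume that $\Omega$ is $L^1$. If $\vartheta_z$ are finite measures on the boundary at infinity $\partial\tN$ with $\vartheta_{\gamma\lambda z}=\lambda_*\vartheta_z$, then $\vartheta_z=0$ almost everywhere.
\end{cor}

\begin{proof}
Otherwise, restrict to the invariant set where $\vartheta_z\neq0$ and normalize $\vartheta_z$. Consider the extension $\Omega\times\partial\tN$ with the measure $\int\delta_z\otimes\vartheta_z\,d\mu$. Let $p(z,\eta)$ be the point at distance $R$ from $q(z)$ on the ray to $\eta$. By convexity, $d(p(\gamma z,\eta),p(z,\eta))\leq d(q(\gamma z),q(z))$. So Proposition \ref{poinc} bounds $R$, which was arbitrary.
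\end{proof}

\subsection{Existence}

Let $\mathcal F=L^2_{loc}(\tM,\tN)$. This is a Polish space, on which $\Gamma\times\Lambda$ acts by $f\mapsto\lambda\circ f\circ\gamma^{-1}$. Let $E_U(f)\in[0,\infty]$ be the energy of $f$ on an open set $U$. We use the following standard facts \cite{KS}. The energy is lower semicontinuous. On a ball $U$ there is a Poincar\'e inequality
\begin{equation}\label{locP}
\int_U\int_Ud(f(x),f(x'))^2\,dx\,dx'\leq C_UE_U(f),
\end{equation}
and the Rellich compactness theorem holds. The Dirichlet problem on a ball has a unique energy minimizing solution, which is smooth in the interior. The distance between two solutions is subharmonic.

\begin{thm}\label{exist}
If $\Omega$ is $L^2$, then some extension of $\Omega$ carries an equivariant family of smooth harmonic maps $f_z:\tM\to\tN$ with $\E\int\chi_M|df_z|^2<\infty$.
\end{thm}

\begin{proof}
Let $p(f)$ be the barycenter in $\tN$ of the push-forward by $f$ of the normalized measure $\chi_M\,dx$. Barycenters are $1$-Lipschitz for the $L^1$ Wasserstein distance \cite{St}. So $p$ is continuous on $\mathcal F$, and it is $\Lambda$-equivariant.

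Let $\mathcal C$ be the set of $\Gamma\times\Lambda$-invariant measures $\mu'$ on $\Omega\times\mathcal F$ that project to $\mu$ and satisfy
\[\mathcal E(\mu'):=\E\int\chi_M|df|^2<\infty,\qquad \E[d(p(f),q(z))]<\infty .\]
Each of them is an extension of $\Omega$. The set $\mathcal C$ is not empty. Indeed, let $f_z(x)$ be the barycenter of $\sum_\gamma\chi_M(\gamma^{-1}x)\,\delta_{q(\gamma^{-1}z)}$. This family is equivariant. For $z\in X$, both $|df_z|$ and $d(f_z,o)$ are bounded on the support of $\chi_M$ by a constant times a finite sum of terms $|a(\gamma z)|$, which are in $L^2(X)$.

Take a sequence $\mu_j\in\mathcal C$ minimizing $\mathcal E$. By invariance, the averages of $E_U(f)$ are bounded along it, for each ball $U$. By \eqref{locP} and Proposition \ref{poinc}, the averages of $d(p(f),q(z))$ are bounded too. On $X$ we have $q(z)=o$. So \eqref{locP} and the Rellich theorem show that the restrictions of the $\mu_j$ to $X\times\mathcal F$ have tight marginals on $\mathcal F$. Their marginal on $X$ is fixed. Hence a subsequence converges against all bounded functions that are measurable in $z$ and continuous in $f$ \cite{JM}. This class of functions is preserved by the action of $\Gamma$ on $X\times\mathcal F=\Lambda\backslash(\Omega\times\mathcal F)$. The limit therefore defines an invariant measure $\mu'$. By lower semicontinuity, $\mu'$ belongs to $\mathcal C$ and minimizes $\mathcal E$.

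Let $D\subset\tM$ be a small ball whose closed translates are disjoint. Let $Rf$ be obtained from $f$ by solving the Dirichlet problem on every $\gamma D$. The map $R$ commutes with $\Gamma\times\Lambda$. It is Borel, because on sets of locally bounded energy the traces, and hence the solutions, depend continuously on $f$ in $L^2$. It does not increase the energy on any $\gamma D$, and it does not change $f$ elsewhere. So \eqref{locP} shows that $R_*\mu'\in\mathcal C$. Moreover,
\[\mathcal E(\mu')-\mathcal E(R_*\mu')=\E[E_D(f)-E_D(Rf)] .\]
By minimality, $f=Rf$ almost everywhere for $\mu'$. Countably many such balls cover $\tM$, so almost every $f$ is smooth and harmonic.
\end{proof}

\section{The Higgs field of a harmonic family}

Extend the metric and the curvature tensor of $N$ complex multilinearly, and put $K(Z,W)=\langle R(Z,W)\overline W,\overline Z\rangle$. For real orthonormal vectors this is the sectional curvature. For a smooth map $f:\tM\to\tN$, let $\theta$ be the restriction of $df$ to $T^{1,0}\tM$. It is a $(1,0)$-form with values in $f^*T\tN\otimes\mathbb C$, and it plays the role of the Higgs field. The real $(1,1)$-form
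\[\alpha_f=\sqrt{-1}\,\langle\theta\wedge\overline\theta\rangle\]
is semi-positive, and its trace is a constant multiple of $|df|^2$. If $f$ is harmonic, the formula of Siu and Sampson (\cite{Siu}, \cite{Sam}, \cite[Chapter 6]{ABCKT}) reads
\begin{equation}\label{SS}
\sqrt{-1}\,\partial\overline\partial\alpha_f\wedge\omega^{m-2}=\Big(c_1|\overline\partial\theta|^2-c_2\sum_{i,j}K(\theta(e_i),\theta(e_j))\Big)\omega^m .
\end{equation}
Here $e_i$ is a unitary frame, $\overline\partial$ is defined by the pulled back Levi-Civita connection, and $c_1,c_2$ are positive constants.

\begin{thm}\label{higgs}
Assume that $K\leq0$, and let $f_z$ be a family as in Theorem \ref{exist}. Then almost every $f=f_z$ has the following properties.
\begin{enumerate}
\item $\overline\partial\theta=0$, and $K(Z,W)=0$ for all $Z,W$ in the image of $\theta$.
\item The function $1+|df|^2$ is integrable over the preimage of every compact set.
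\item The complex rank of $\theta$ is at least two at some point.
\end{enumerate}
\end{thm}

\begin{proof}
Multiply \eqref{SS} by $\chi_M$, integrate by parts twice, and average. The left side becomes
\[\E\int\sqrt{-1}\,\partial\overline\partial\chi_M\wedge\alpha_{f_z}\wedge\omega^{m-2},\]
which vanishes by \eqref{stokes}. Only finiteness of the average energy is needed for this. All terms on the right side of \eqref{SS} are nonnegative, so they vanish on $\{\chi_M>0\}$, and by invariance everywhere. The frame is arbitrary, so (1) follows. Statement (2) is Lemma \ref{mt} with $v_z=1+|df_z|^2$.

Suppose that $f$ satisfies (1) and (2), and that $\theta$ has rank at most one everywhere. We have $\partial\theta=0$ by symmetry of the Hessian, and $\overline\partial\theta=0$ by (1). So $\alpha_f$ is closed. Take a smooth compactly supported function $\phi\geq0$ on $\tN$, and put
\[T=(\phi\circ f)\,\alpha_f .\]
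At any point we can write $\theta=\xi\otimes Z$ for a covector $\xi$ of type $(1,0)$. Then $\alpha_f$ is a multiple of $\xi\wedge\overline\xi$, while $d(\phi\circ f)$ is a combination of $\xi$ and $\overline\xi$. Hence $T$ is closed. It is semi-positive, and it is integrable by (2).

As $M$ is negatively curved, $\omega=d\eta$ on $\tM$ for a bounded form $\eta$ \cite{Gr2}. Since $m\geq2$, we can write
\[T\wedge\omega^{m-1}=d(T\wedge\eta\wedge\omega^{m-2}).\]
Both this form and its primitive are integrable. The Stokes theorem for complete manifolds \cite{Ga} gives $\int T\wedge\omega^{m-1}=0$, so $T=0$. As $\phi$ was arbitrary, $f$ is constant. This contradicts (2), because $\tM$ has infinite volume.
\end{proof}

\begin{cor}\label{real}
If $N$ is a closed real hyperbolic manifold, then there is no $L^2$ coupling from $\pi_1(M)$ to $\pi_1(N)$.
\end{cor}

\begin{proof}
Here $K(Z,W)=|\langle Z,\overline W\rangle|^2-|Z|^2|W|^2$, which is negative unless $Z$ and $W$ are dependent. So (1) and (3) in Theorem \ref{higgs} are incompatible.
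\end{proof}

\section{Couplings and holomorphic maps}

\begin{definition}[\cite{Siu}]
A K\"ahler manifold has \emph{strongly negative curvature} if $K(Z,W)\leq0$ for all complex tangent vectors $Z,W$, with equality only when the $(1,1)$-component of $Z\wedge W$ is zero.
\end{definition}

This implies negative sectional curvature, and hence negative holomorphic bisectional curvature. In this section $N$ is a compact K\"ahler manifold with strongly negative curvature. Let $\mathcal H\subset\mathcal F$ be the Borel set of nonconstant holomorphic or anti-holomorphic maps. These maps are harmonic. By Yau's Schwarz lemma \cite{Ya}, they have a common Lipschitz constant.

\begin{lemma}\label{uniq}
On any coupling from $\Gamma$ to $\Lambda$, integrable or not, two equivariant families $f_z,g_z\in\mathcal H$ agree almost everywhere.
\end{lemma}

\begin{proof}
The function $(1+d^2)^{1/2}$ on $\tN\times\tN$ is smooth, convex and Lipschitz. So the functions $w_z=(1+d(f_z,g_z)^2)^{1/2}$ satisfy the hypotheses of Lemma \ref{sub}, and they are harmonic.

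Suppose that $f_z\neq g_z$. Choose a point where their values differ and $df_z\neq0$. There $df_z$ has real rank at least two, so its image is not tangent to the geodesic joining the two values. In negative curvature, the second variation formula then gives $\Delta w_z>0$ at this point. This is a contradiction.
\end{proof}

\begin{thm}\label{holo}
If $\Omega$ is $L^2$, then it carries a unique equivariant family $f_z\in\mathcal H$. Almost every $f_z$ is proper.
\end{thm}

\begin{proof}
Let $\mu'$ be the measure on $\Omega\times\mathcal F$ constructed in Theorem \ref{exist}, and let $f$ satisfy the conclusions of Theorem \ref{higgs}. Let $V$ be the image of $\theta$ at a point. Decompose vectors as $Z=Z'+Z''$ according to type. By strong negativity,
\[Z'\otimes W''=W'\otimes Z''\qquad\text{for all }Z,W\in V .\]
If some $Z\in V$ has both components nonzero, this forces $V=\mathbb CZ$. So wherever $\dim V\geq2$, the space $V$ lies in exactly one of $T^{1,0}\tN$ and $T^{0,1}\tN$. By Theorem \ref{higgs}(3), $f$ is holomorphic or anti-holomorphic on a nonempty open set. A harmonic map between K\"ahler manifolds with this property is holomorphic or anti-holomorphic everywhere \cite{Siu}. Thus $f\in\mathcal H$.

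If $f$ were not proper, the Lipschitz bound would give a compact set whose preimage contains infinitely many disjoint unit balls. This contradicts Theorem \ref{higgs}(2).

Finally, write $\mu'=\int\delta_z\otimes\sigma_z\,d\mu$. The extension with measure $\int\delta_z\otimes\sigma_z\otimes\sigma_z\,d\mu$ carries two equivariant families in $\mathcal H$. By Lemma \ref{uniq} they agree, so $\sigma_z$ is a Dirac mass. This gives a family on $\Omega$ itself, and it is unique by the same lemma.
\end{proof}

\begin{thm}\label{taut2}
Assume that $M$ and $N$ both have strongly negative curvature and dimension at least two, and that $\Omega$ is an $L^2$-measure equivalence. Then almost every $f_z$ in Theorem \ref{holo} is biholomorphic or anti-biholomorphic.
\end{thm}

\begin{proof}
The squared distance from a point of $\tM$ is strictly plurisubharmonic, so compact analytic subsets of $\tM$ are finite. Hence the proper maps $f_z$ have finite fibers, and $\dim M\leq\dim N$. By symmetry the dimensions are equal. So $f_z$ is surjective.

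Both manifolds have negative Ricci curvature. By the theorem of Aubin and Yau, they carry K\"ahler--Einstein metrics with Einstein constant $-1$. Let $dV_M,dV_N$ be their volume forms and $V_M,V_N$ their total volumes. The Schwarz lemma for volume forms \cite{Ya} gives $|f_z^*dV_N|\leq dV_M$. By \eqref{mt2} and surjectivity,
\[\mu(X)V_M\geq\E\int\chi_M|f_z^*dV_N|=\int_Y\int(\chi_N\circ f_z)|f_z^*dV_N|\,d\mu\geq\mu(Y)V_N .\]
Exchanging $M$ and $N$ gives the opposite inequality. Therefore $|f_z^*dV_N|=dV_M$ everywhere. So $f_z$ is a proper local diffeomorphism onto the simply connected manifold $\tN$, and it is bijective.
\end{proof}

\section{Integrable couplings of ball quotients}

In this section $\tM=\tN=\B$ is the ball of dimension $n\geq2$, with the metric whose sectional curvatures fill $[-4,-1]$. Put $k=2n$ and $c=2/\sqrt k$.

\begin{thm}\label{taut1}
If $\Omega$ is an $L^1$-measure equivalence, then it carries an equivariant family of isometries of $\B$.
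\end{thm}

\subsection{Natural maps}

Let $\nu_x$ be the visual probability measure on $\partial\B$ seen from $x$, and let $P(x,\xi)=d\nu_x/d\nu_o(\xi)$. The function $P(\cdot,\xi)$ is harmonic, and $|\nabla\log P|=k$. The map
\[\Theta(x)=P(x,\cdot)^{1/2}\]
from $\B$ to the unit sphere of $L^2(\nu_o)$ multiplies lengths by $1/c$. A probability measure on $\partial\B$ without atoms has a barycenter, which is the unique critical point of the average of the Busemann functions. The barycenter of $\nu_x$ is $x$.

\begin{thm}[\cite{BCG}]\label{bcg}
Let $(T,\zeta)$ be a finite measure space, and let $\pi:T\to\partial\B$ be a map such that $\pi_*\zeta$ has no atoms. For a unit vector $u$ in the real space $L^2(\zeta)$, let $\beta(u)$ be the barycenter of $\pi_*(u^2\zeta)$. Then $\beta$ is $C^1$, and its Jacobian along any tangent $k$-plane is at most $c^k$. If equality holds for some plane at $u$, then $\|d\beta_u\|\leq c$.
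\end{thm}

We recall why the space $T$ may be arbitrary. Let $Q$ be the average of the squares of the differentials of the Busemann functions at $\beta(u)$, with respect to $\pi_*(u^2\zeta)$. Implicit differentiation and the Cauchy--Schwarz inequality bound the Jacobian by $2^k(\det Q)^{1/2}/\det({\rm Id}-Q-JQJ)$. By \cite[Appendice B]{BCG}, this quantity is maximal exactly at $Q={\rm Id}/k$, where the same computation gives $\|d\beta_u\|\leq c$.

The action of $\Gamma$ on $X\times\partial\B$ is amenable. So there is a measurable map $\kappa:\Omega\times\partial\B\to{\rm Prob}(\partial\B)$ with $\kappa(\gamma\lambda z,\gamma\xi)=\lambda_*\kappa(z,\xi)$ \cite[Section 4.3]{Zi}. Put
\[\varrho_{z,x}=\int\kappa(z,\xi)\,d\nu_x(\xi).\]

\begin{lemma}
For almost every $z$, the measures $\varrho_{z,x}$ have no atoms.
\end{lemma}

\begin{proof}
The set of atoms is countable and independent of $x$. The functions $u_\eta(x)=\varrho_{z,x}(\{\eta\})$ are harmonic, with $\sum u_\eta\leq1$ and $|\nabla u_\eta|\leq ku_\eta$. So $w_z=\sum u_\eta^2$ is an invariant family with bounded gradient, and $\Delta w_z=2\sum|\nabla u_\eta|^2$. By Lemma \ref{sub}, each $u_\eta$ is constant. Thus the atomic part of $\varrho_{z,x}$ does not depend on $x$, and it vanishes by Corollary \ref{nomeas}.
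\end{proof}

Let $f_z(x)$ be the barycenter of $\varrho_{z,x}$. This family is equivariant. We have $f_z=\beta\circ\Theta$, where $T=\partial\B\times\partial\B$ has the measure $\int\delta_\xi\otimes\kappa(z,\xi)\,d\nu_o(\xi)$ and $\pi$ is the second projection. By Theorem \ref{bcg}, $|{\rm Jac}\,f_z|\leq1$, and $df_z$ is an isometry wherever equality holds. Exchanging $\Gamma$ and $\Lambda$, we obtain in the same way maps $g_z:\tN\to\tM$ with $|{\rm Jac}\,g_z|\leq1$.

\subsection{A degree}

Choose a smooth triangulation of $M$, order its vertices, and lift it to $\tM$. Let $D$ be the sum of one lift of each top simplex, oriented as $M$ is. Choose one lift $v$ of each vertex, and put $F_z(\gamma v)=q(\gamma^{-1}z)$. Extend $F_z$ over the simplices by iterated geodesic cones. This gives an equivariant family of locally Lipschitz maps $F_z:\tM\to\tN$.

The length of the image of an edge is an integrable function of $z\in X$. The images of simplices of dimension at least two have uniformly bounded volume, counted with multiplicity \cite{IY}. Since triangles are thin, the image of a simplex lies within a bounded distance of the images of its edges.

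Fix a compact set $A\subset\tN$. It follows that the number of translates $\lambda A$ meeting the image of a given simplex is integrable over $X$. By \eqref{mt1}, for almost every $z$ only finitely many simplices have an image meeting $A$. Hence $F_z$ is proper, and it has a degree $\delta(z)$. The function $\delta$ is invariant under $\Gamma\times\Lambda$.

Let $\psi_z$ be a uniformly bounded family of continuous $k$-forms on $\tN$ with $\psi_{\gamma\lambda z}=\lambda_*\psi_z$. Apply \eqref{mt1} to $u(z,\gamma,\lambda)=\int_{\gamma D}F_z^*((\chi_N\circ\lambda^{-1})\psi_z)$. The sums converge absolutely by the volume bound, and we obtain
\begin{equation}\label{deg}
\E\int_DF_z^*\psi_z=\int_Y\delta(z)\int_{\tN}\chi_N\psi_z\;d\mu .
\end{equation}

\begin{lemma}\label{homot}
Let $\vol$ be the volume form of $\B$, and let $\epsilon$ be a bounded $\Gamma\times\Lambda$-invariant function on $\Omega$. Then
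\[\E\Big[\epsilon\int_DF_z^*\vol\Big]=\E\Big[\epsilon\int_Df_z^*\vol\Big],\qquad
\E\int_D(g_z\circ F_z)^*\vol=\mu(X)\,\vol(M).\]
\end{lemma}

\begin{proof}
In each identity we compare two maps of the form $\beta_1\circ\Theta$ and $\beta_2\circ\Theta\circ F_z$. Here $\beta_i$ is the barycenter map of a space $T_i$ as in Theorem \ref{bcg}. The maps $(\beta_1\circ\Theta,\beta_2\circ\Theta)$ are $(f_z,{\rm id})$ in the first identity and $({\rm id},g_z)$ in the second.

Regard $L^2(T_1)$ and $L^2(T_2)$ as orthogonal subspaces of $L^2(T_1\sqcup T_2)$, and let $\beta$ be the barycenter map of $T_1\sqcup T_2$. For an ordered simplex $\sigma$ of $\tM$, put $A_1\sigma=\Theta\circ\sigma$ in the first unit sphere and $A_2\sigma=\Theta\circ F_z\circ\sigma$ in the second. Write $*$ for the spherical join, formed by the vectors $u_1\cos t+u_2\sin t$ with $0\leq t\leq\pi/2$. The prism operator
\[\Pi[v_0,\dots,v_j]=\sum_{i=0}^j(-1)^iA_1[v_0,\dots,v_i]*A_2[v_i,\dots,v_j]\]
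satisfies $\partial\Pi+\Pi\partial=A_2-A_1$. The volume of a join is at most a constant times the product of the volumes of its factors, a point having volume one. The first factor has bounded volume. The second has bounded volume too, unless it is an edge, in which case its length is integrable in $z$.

By Theorem \ref{bcg}, for a simplex $\sigma$ of dimension $k-1$ the number
\[I_z(\sigma)=\int_{\beta_*\Pi\sigma}\vol\]
is therefore integrable over $X$. The chain $\beta_*\Pi\sigma$ consists of barycenters of convex combinations of equivariant measures, so $I_{\gamma\lambda z}(\gamma\sigma)=I_z(\sigma)$. Hence $\E[\epsilon I_z]$ is a cochain on $M$, and it vanishes on $\partial D$ because $D$ projects to a cycle. By the Stokes theorem, $I_z(\partial D)$ is the difference of the two integrals being compared.
\end{proof}

\subsection{Proof of Theorem \ref{taut1}}

Use \eqref{deg} with $\psi_z=g_z^*\vol$, and then with $\psi_z=\epsilon(z)\,\vol$, where $\epsilon$ is the sign of $\delta$. Together with Lemma \ref{homot}, this gives
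\begin{align*}
\mu(X)\,\vol(M)&=\int_Y\delta(z)\int\chi_N\,g_z^*\vol\;d\mu\ \leq\ \vol(N)\int_Y|\delta|\,d\mu\\
&=\E\Big[\epsilon\int_Df_z^*\vol\Big]\ \leq\ \E\int_D|{\rm Jac}\,f_z|\ \leq\ \mu(X)\,\vol(M).
\end{align*}
So equality holds throughout. By invariance and continuity, $|{\rm Jac}\,f_z|=1$ everywhere for almost every $z$. Then $f_z$ is a local isometry of $\B$, hence an isometry. \qed

\section{Rigidity of the fundamental group}\label{s7}

Let $N$ be a compact K\"ahler manifold of dimension $n\geq2$ with strongly negative curvature. Put $\Gamma=\pi_1(N)$ and $G={\rm Aut}^\pm(\tN)$. By the Schwarz lemma for volume forms, $G$ preserves the K\"ahler--Einstein volume, and hence the K\"ahler--Einstein metric. So $G$ is a closed subgroup of an isometry group, and $\Gamma$ is a cocompact lattice in $G$. If $\tN$ is the ball, then $G$ is its full isometry group.

\begin{thm}\label{main}
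Let $p=2$, or let $p=1$ and $\tN=\B^n$. If a finitely generated group $H$ is $L^p$-measure equivalent to $\Gamma$, then there is a homomorphism $\rho:H\to G$ with finite kernel whose image is a lattice.
\end{thm}

\begin{proof}
We follow the method of \cite{Fu} and \cite{BFS}. Let $(\Sigma,\mu_0)$ be an $L^p$-measure equivalence from $\Gamma$ to $H$. Let $X_0$ and $Y_0$ be fundamental domains for $H$ and $\Gamma$ satisfying the integrability conditions, with associated maps $a_0:\Sigma\to H$ and $b_0:\Sigma\to\Gamma$.

The space $\Omega=(\Sigma\times\Sigma)/H$ is a coupling from $\Gamma$ to $\Gamma$, with $X=X_0\times Y_0$. For $(s,t)\in X$ we have $a(\gamma s,t)=b_0(a_0(\gamma s)^{-1}t)$. The cocycle identity and the triangle inequality give
\[\big\|\,|b_0(h\,\cdot)|\,\big\|_{L^p(Y_0)}\leq C|h|\qquad(h\in H).\]
So $\Omega$ is $L^p$, and by symmetry it is an $L^p$-measure equivalence. Theorem \ref{taut2} or Theorem \ref{taut1} provides a map $\Phi:\Sigma\times\Sigma\to G$ with
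\[\Phi(\gamma hs,\gamma'ht)=\gamma'\,\Phi(s,t)\,\gamma^{-1}\qquad(\gamma,\gamma'\in\Gamma,\ h\in H).\]

Divide $\Sigma^3$ by the diagonal action of $H$ and by the action of $\Gamma$ on the middle factor. The quotient is again a coupling from $\Gamma$ to $\Gamma$. Both $\Phi(t,u)\Phi(s,t)$ and $\Phi(s,u)$ are equivariant families on it, so they agree by Lemma \ref{uniq}. For a generic $s_0$, the map $\Psi=\Phi(s_0,\cdot)$ therefore satisfies
\[\Phi(t,u)=\Psi(u)\Psi(t)^{-1},\qquad\Psi(\gamma t)=\gamma\Psi(t)\]
almost everywhere. Since $\Phi$ is $H$-invariant, $\Psi(t)^{-1}\Psi(ht)$ is almost everywhere constant. Call this constant $\rho(h)^{-1}$. Then $\rho$ is a homomorphism, and
\[\Psi(\gamma ht)=\gamma\,\Psi(t)\,\rho(h)^{-1}.\]

For compact $A\subset G$ we have
\[\mu_0(\Psi^{-1}(A))=\int_{Y_0}\#\{\gamma:\gamma\Psi(t)\in A\}\,d\mu_0\leq\mu_0(Y_0)\,\#(\Gamma\cap AA^{-1})<\infty .\]
Choose $A$ so that $X_1=X_0\cap\Psi^{-1}(A)$ has positive measure. If $A'\subset G$ is compact, then the sets $hX_1$ with $\rho(h)\in A'$ are disjoint and lie in $\Psi^{-1}(AA'^{-1})$. So there are only finitely many such $h$. Thus $\rho$ has finite kernel and discrete image.

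Finally, $\Psi$ pushes the finite $\Gamma$-invariant measure on $\Sigma/H$ to a finite $\Gamma$-invariant measure on $G/\rho(H)$. Averaging its translates over $G/\Gamma$ gives a finite $G$-invariant measure. Hence $\rho(H)$ is a lattice.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
The relation of $L^p$-measure equivalence is transitive \cite[Appendix A]{BFS}. It is unaffected by passing to a subgroup of finite index or by dividing by a finite normal subgroup.

For $n\geq2$, lattices in ${\rm PU}(n,1)$ are square integrable, by a theorem of Shalom \cite{Sh}. So each of them is $L^2$-measure equivalent to any torsion-free cocompact lattice, the coupling being the group itself. Statement (1) now follows from Theorem \ref{main}.

For (2), note that the canonical bundle of $N$ is ample. By Frankel's theorem \cite{Fr}, a finite cover of $N$ is the product of a locally Hermitian symmetric manifold and a manifold whose universal cover has discrete automorphism group. Both factors are aspherical, and $\Gamma$ does not contain $\mathbb Z^2$. So only one factor occurs, and in the symmetric case it is a ball quotient. Under the hypothesis of (2), the group $G$ is therefore discrete. Its lattices are its subgroups of finite index, and these are commensurable with $\Gamma$. Theorem \ref{main} completes the proof.
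\end{proof}

\end{document}
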